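```latex
\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ttt}[theorem]{}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\Qb}{\breve{\mathbb Q}_p}
\newcommand{\calA}{\mathscr A}
\newcommand{\calD}{\mathscr D}
\newcommand{\calI}{\mathscr I}
\newcommand{\calL}{\mathscr L}
\newcommand{\calM}{\mathscr M}
\newcommand{\calN}{\mathscr N}
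\newcommand{\calO}{\mathscr O}
\newcommand{\calV}{\mathscr V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[On the Honda--Tate theorem in higher degree]
{On the Honda--Tate theorem for higher \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$. We determine which polynomials occur as the characteristic
polynomial of the Frobenius on the $n$-th \'etale cohomology of a smooth
projective variety over a given finite field $\bbF_q$, provided that no
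irreducible factor has only the slopes $0$ and $n$. For odd $n$, the
classical necessary conditions are sufficient. For even $n$, they are
sufficient up to a factor whose zeroes are $q^{n/2}$ times roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bbF_q$ be a field with $q=p^h$ elements and $k$ an algebraic closure.
For a smooth projective variety $X$ over $\bbF_q$, we write $\Phi_X^{(n)}$
for the characteristic polynomial of the geometric Frobenius $\Frob$ on
$H^n(X_k,\bbQ_l)$. Our subject is the set of polynomials arising in this
way, for fixed $q$ and $n$.

Three restrictions have long been known. To state them, let $\nu_q$ be the
valuation of $\overline\bbQ_p$ with $\nu_q(q)=1$. The \emph{slopes} of a
polynomial are the valuations of its zeroes.

\begin{theorem}[Deligne, Katz, Manin, Messing]\label{class}
The polynomial $\Phi=\Phi_X^{(n)}$ lies in $\bbZ[T]$ and does not depend on
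$l\ne p$. It has the following properties.
\begin{enumerate}
\item[a)] Its complex zeroes have absolute value $q^{n/2}$.
\item[b)] For odd $n$, its real zeroes have even multiplicity.
\item[c)] If a monic irreducible $Q\in\bbQ_p[T]$ divides $\Phi$ exactly $m$
times, then $m\,\nu_q(Q(0))\in\bbZ$.
\end{enumerate}
\end{theorem}

\begin{defi}
Let $\Phi\in\bbZ[T]$ be monic. We call $\Phi$ \emph{admissible} of weight
$n$ if it satisfies a), b), and c). It is of \emph{Tate type} of weight $n$
if its zeroes are $q^{n/2}$ times roots of unity. An irreducible factor of
$\Phi$ over $\bbQ$ is \emph{extremal} if it has no slope other than $0$
and~$n$.
\end{defi}

\begin{rems}
i) For $n=1$, the theorem of T.~Honda and J.~Tate \cite{Ho,Ta} says that
every admissible polynomial occurs, and does so on an abelian variety.

ii) A.-S.~Elsenhans and J.~Jahnel \cite{EJ} discovered a further restriction
for $\dim X=n$ even. If $\phi$ is the characteristic polynomial of $\Frob$ on
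$H^n(X_k,\bbQ_l(n/2))$, then $(-2)^{\deg\phi}\phi(-1)$ lies in
$\bbQ^2\cup p\,\bbQ^2$. This raises the question of how much of the
Honda--Tate theorem survives for $n>1$, and whether more restrictions are
waiting to be found.

iii) It is easy to make a given polynomial \emph{divide} some $\Phi_X^{(n)}$.
One extracts $n$-th roots of its zeroes and applies Honda's theorem. The
difficulty is to get rid of all the other eigenvalues. The theory of motives
does not address this, as it produces direct summands of cohomology groups.
Under the Tate conjecture, motives over $\bbF_q$ were classified by
J.\,S.~Milne \cite[\S2]{Mi1}. See \cite{Mi2} for the recent proof of that
conjecture for abelian varieties, which is not used here.

iv) The closest results on a full cohomology group concern $K3$ surfaces.
L.~Taelman \cite{Tae}, assuming semistable reduction, realized the
transcendental part of every polynomial that satisfies the known conditions
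for $K3$ surfaces, after an unspecified finite extension of $\bbF_q$.
K.~Ito \cite{It} removed the assumption under restrictions on the
characteristic.
\end{rems}

\begin{ttt}
We shall prove that, extremal factors aside, the Honda--Tate theorem holds in
every degree. The base field is not extended, the multiplicities are the
prescribed ones, and $p$ is arbitrary.
\end{ttt}

\begin{theorem}\label{main}
Let $d>n\ge2$ and let $\Phi$ be an admissible polynomial of weight $n$
without extremal factor. Then there is a smooth, projective, geometrically
connected variety $X$ of dimension $d$ over $\bbF_q$ such that
$$
\Phi_X^{(n)}=\begin{cases}
\Phi&\text{if $n$ is odd,}\\
\Phi\,\Psi,\ \text{ with $\Psi$ of Tate type,}&\text{if $n$ is even.}
\end{cases}
$$
Moreover, for $i<n$, the polynomial $\Phi_X^{(i)}$ is $1$ if $i$ is odd and
of Tate type if $i$ is even.
\end{theorem}

For even $n$, the \emph{transcendental part} of $\Phi_X^{(n)}$ is what
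remains when all factors of Tate type are removed. Since admissibility is a
condition on each irreducible factor and its multiplicity,
Theorems~\ref{class} and~\ref{main} combine as follows.

\begin{corollary}\label{iff}
Let $n\ge2$ and let $\Phi\in\bbZ[T]$ be monic without extremal factor.
\begin{enumerate}
\item[a)] For odd $n$, one has $\Phi=\Phi_X^{(n)}$ for some smooth projective
$X$ over $\bbF_q$ if and only if $\Phi$ is admissible.
\item[b)] Let $n$ be even and suppose that $\Phi$ has no non-constant factor
of Tate type. Then $\Phi$ is the transcendental part of some $\Phi_X^{(n)}$
if and only if it is admissible.
\end{enumerate}
\end{corollary}

\begin{rems}
i) An extremal factor of an admissible polynomial has $0$ among its slopes.
So the hypothesis is fulfilled whenever no zero is a $p$-adic unit. In
particular, it is always fulfilled after one Tate twist,
cf.~Corollary~\ref{twist}.

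ii) Some extremal factors occur, for instance on the square of an ordinary
elliptic curve. We do not know whether all of them can be realized in the
sense of Theorem~\ref{main}. We also do not control $\Psi$ in general. It
cannot be dispensed with, because of the hyperplane class.

iii) The bound $d>n$ is sharp, since for $d=n$ odd and $\Phi=1$, say, nothing
is at stake but for $d=n$ even the theorem of \cite{EJ} constrains the pair
$(\Phi,\Psi)$ in a way that fails for $d=n+1$. More precisely,
Example~\ref{three} gives a polynomial that occurs on a threefold and on no
surface. Theorem~\ref{main} itself makes no assertion about middle
cohomology.
\end{rems}

\begin{rems}
i) The plan of the proof is as follows. If a CM field $E$ acts on an abelian
variety and $H^1$ has rank $n$ over $E$, then $H^n$ contains
$\ext^n_E H^1$. This is the space that A.~Weil \cite{We} used to construct
exceptional Hodge classes. We let the abelian variety move over a compact
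unitary Shimura variety whose group has many non-compact factors. A vanishing
theorem in the manner of Y.~Matsushima and G.~Shimura \cite{MS} shows that,
up to degree $n$, only $\ext^n_EH^1$ and Tate classes survive on the total
space.

ii) For this, $E$ has to be very large, which makes the multiplicities too
large. We correct them by dividing by a Galois group. This requires a smooth
moduli space in characteristic $p$ on which the Galois group acts, although
$p$ is highly ramified in $E$. Ours is a symmetric blow-up of a splitting
model in the sense of G.~Pappas and M.~Rapoport \cite{PR}. To descend one of
its components to $\bbF_q$ with the right Frobenius, we use a virtual abelian
variety, a notion due to R.~Kottwitz \cite[\S10]{Ko}. The quotient is made
smooth by a device of J.-P.~Serre \cite{Se}.
\end{rems}

\section{The proofs}

\begin{ttt}\textbf{Proof of Theorem \ref{class}.}
Integrality, independence of $l$, and a) are in \cite[(1.6)]{De1}. For odd
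$n$, the Hard Lefschetz theorem \cite[(4.1.1)]{De2} makes $\Frob$ a
symplectic similitude with multiplier $q^n$, which gives b).

By \cite{KM}, $\Phi$ is the characteristic polynomial of $F^h$, for $F$ the
semilinear Frobenius on $H^n_{\rm cris}(X/W(\bbF_q))[1/p]$. The $Q$-primary
subspace is stable under $F$. On it, the determinant $\pm Q(0)^m$ of $F^h$ is
the norm from $W(\bbF_q)[1/p]$ to $\bbQ_p$ of the determinant of a matrix of
$F$. This implies c), cf.~\cite{Man}.\qed
\end{ttt}

\begin{nota}
A bar denotes the complex conjugation of a CM field $K$, and $K^+$ is its
fixed field. We write $\Qb=W(k)[1/p]$ and normalize $\ord_p(p)=1$.

Let $Y$ be smooth, projective, and geometrically connected over $\bbF_q$, and
let a finite group $\Delta$ act on $Y$. We say that $(Y,\Delta)$
\emph{realizes} $\Phi$ if, for some $l\ne p$, the characteristic polynomial
of $\Frob$ on $H^i(Y_k,\bbQ_l)^\Delta$ is $\Psi_i$ for $i<n$ and $\Phi\Psi_n$
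for $i=n$. Here $\Psi_i$ is required to be $1$ for odd $i$, and to have only
zeroes $q^{i/2}\zeta$, with $\zeta$ a root of unity, for even $i$. A trivial
group is omitted from the notation.
\end{nota}

The heart of the matter is the following statement.

\begin{proposition}\label{key}
Let $n\ge2$, let $K$ be a CM field, and let $\pi\in\calO_K$ satisfy
$\pi\bar\pi=q^n$. For $w\mid p$, put $s_w=\ord_w(\pi)/\ord_w(q)$. Suppose
that $s_w[K_w:\bbQ_p]\in\bbZ$ for every $w\mid p$, and that $0<s_w<n$ for at
least one of them. Then some pair $(Y,\Delta)$ realizes
$\prod_{\sigma\colon K\to\bbC}(T-\sigma(\pi))$.
\end{proposition}

\begin{lemma}\label{serre}
If $(Y,\Delta)$ realizes $\Phi$ and $d>n$, then some variety $X$ of dimension
$d$ realizes $\Phi$. One may arrange that
$H^i(X_k,\bbQ_l)\cong\bigoplus_{j\ge0}H^{i-2j}(Y_k,\bbQ_l)^\Delta(-j)$ for
$i\le n$.
\end{lemma}

\begin{proof}
Let $\bP$ be the projective space of $\bbF_q[\Delta]^{d+1}$ and
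$Y'=Y\times\bP$. The locus where $\Delta$ does not act freely on $Y'$ has
codimension $>d$. Its image $Z$ in the projective variety $Y'/\Delta$ has
smooth complement.

By B.~Poonen's Bertini theorem \cite[Theorem~1.2]{Po}, there is a hypersurface
over $\bbF_q$ that meets this complement transversally and misses a chosen
closed point on each component of $Z$. Repeating this $c=\dim Y'-d$ times, we
reach a smooth projective $X$ of dimension $d$ that is disjoint from $Z$.

The preimage $X'\subset Y'$ of $X$ is cut out by $c$ ample divisors, so its
complement is a union of $c$ affine open sets. Artin's vanishing theorem and
Poincar\'e duality give $H^i(Y'_k,\bbQ_l)\cong H^i(X'_k,\bbQ_l)$ for $i<d$.
Now take $\Delta$-invariants.
\end{proof}

\begin{ttt}\textbf{Proof of Theorem \ref{main}, assuming
Proposition \ref{key}.}
If $X$ and $X'$ realize $\Phi$ and $\Phi'$, then $X\times X'$ realizes
$\Phi\Phi'$, by the K\"unneth formula and the independence of $l$. In view of
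Lemma~\ref{serre}, it is thus enough to treat the $m$-th power of the minimal
polynomial of one number $\pi$. As this is not extremal, we only have to find
a CM field $K$ of degree $m$ over $K_0=\bbQ(\pi)$ for which all
$s_w[K_w:\bbQ_p]$ are integers.

Suppose that $\pi$ is not real. Then $K_0$ is a CM field, and condition c)
says that $m\,s_w[K_{0,w}:\bbQ_p]\in\bbZ$ for all $w\mid p$. By weak
approximation, $K_0^+$ has a totally real extension $K^+$ of degree $m$ with
only one place above each $p$-adic place of $K_0^+$. Take $K=K^+K_0$. At a
place $w\ne\bar w$ of $K_0$, the local degree is multiplied by $m$. At a
place $w=\bar w$, one has $s_w=n/2$ and the local degree is already even.

Suppose that $\pi$ is real, so that all $s_w$ are $n/2$. We may assume that
$m$ is even. For odd $n$, this is condition b), and for even $n$ an additional
factor $T-\pi$ may be absorbed into $\Psi$. Take a totally real extension
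$K^+/K_0$ of degree $m/2$, and a totally imaginary quadratic extension
$K/K^+$ in which no $p$-adic place splits.\qed
\end{ttt}

\begin{nota}
For the rest of this section, $n$, $K$, and $\pi$ are as in
Proposition~\ref{key}. We fix an odd prime $l\ne p$ that splits completely in
$K$. For a $p$-adic place $w$ of an extension of $K$, $s_w$ refers to the
place of $K$ below it. Note that $s_w+s_{\bar w}=n$.
\end{nota}

We first construct a number that behaves like the Frobenius of an abelian
variety over $\bbF_q$ and has norm $\pi$. It is allowed denominators at $l$.

\begin{lemma}\label{alpha}
There is a $K$-algebra $L=K[\alpha]$ of degree $n$, which is a product of CM
fields, with the following properties.
\begin{enumerate}
\item[a)] $\alpha\bar\alpha=q$, ${\rm N}_{L/K}(\alpha)=\pi$, and $\alpha$ is
integral over $\bbZ[1/pl]$.
\item[b)] For each place $y\mid p$ of $L$, one has
$\ord_y(\alpha)/\ord_y(q)=s_y/n$ and $(s_y/n)[L_y:\bbQ_p]\in\bbZ$.
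\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_n=(-1)^n\pi$ and consider the polynomials
$P=T^n+c_1T^{n-1}+\dots+c_n$ over $K$ with
$$c_{n-j}=c_n\bar c_j/q^j\qquad(0<j<n).$$
Their zeroes in any complex embedding are stable under $z\mapsto q/\bar z$.
The tuples $(c_1,\dots,c_{n-1})$ form a $K^+$-vector space $U$, the fixed
space of a semilinear involution of $K^{n-1}$. Its origin corresponds to
$P_0=T^n+c_n$. The points with coordinates in $\calO_K[1/pl]$ are dense in
$(U\otimes\bbR)\times(U\otimes\bbQ_p)$. So we may impose one non-empty open
condition at each place of $K^+$ above $\infty$ and~$p$.

At the infinite places, let $P$ be close to $P_0$. The zeroes of $P_0$ are
simple and lie on the circle $|z|=\sqrt q$. By the symmetry, the same holds
for $P$. Thus $L=K[T]/(P)$ is a product of CM fields, and the class $\alpha$
of $T$ satisfies a).

At a place $w=\bar w$ above $p$, let $P$ again be close to $P_0$. Its Newton
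polygon is then a line. Here $s_w/n=1/2$ and $[K_w:\bbQ_p]$ is even, so b)
holds above $w$.

At a pair $w\ne\bar w$, the local component of $U$ is identified with
$K_w^{n-1}$. Let $P$ be irreducible over $K_w$, and hence over $K_{\bar w}$.
Then b) holds above $w$ and $\bar w$, by the hypothesis on $s_w$. This
condition is open. To see that it is non-empty, take a central division
algebra of degree $n$ over $K_w$. Its reduced norm is surjective, so it has
an element of reduced norm $\pi$. Multiplying by a general element of reduced
norm $1$, we make the reduced characteristic polynomial separable. That
polynomial is then irreducible with constant term $c_n$.
\end{proof}

Below, $\dagger$ denotes the adjoint with respect to a polarization, and
$\omega\subset H^1_{\rm dR}$ is the Hodge filtration. An
\emph{$l$-quasi-isogeny} is an invertible element of
$\Hom(\,\cdot\,,\,\cdot\,)\otimes\bbZ[1/l]$.

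\begin{lemma}\label{point}
There is a CM field $E\supset K$, Galois over $\bbQ$, such that $w\ne\bar w$
for all $w\mid p$, the residue degree at $p$ is at least $n$, the ramification
index $e$ is at least $4$, and the numbers $a_w=es_w/n$ are integers. Put
$\Delta=\Gal(E/K)$ and $\fb=\prod_{w\mid p}w^{e-a_w}$. One can choose $E$ so
that there is, in addition, a polarized abelian variety $(A,\lambda)$ of
dimension $n[E:\bbQ]/2$ over $k$ with the following properties.
\begin{enumerate}
\item[a)] There is an action $\iota$ of $\calO_E$ on $A$ with
$\iota(x)^\dagger=\iota(\bar x)$, and an action of $\Delta$ on $(A,\lambda)$
with $g\iota(x)g^{-1}=\iota(gx)$.
\item[b)] The $p$-primary part of $\ker\lambda$ is $A[\fa]$, for $\fa$ a power
of $\prod_{w\mid p}w$. Moreover, $\omega=\fb H^1_{\rm dR}(A)$.
\item[c)] There is an $E$-linear quasi-endomorphism $\alpha$ of $A$, with
$\alpha\alpha^\dagger=q$ and determinant $\pi$ over $E$ on $V_lA$, such that
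$u=\Fr\circ\,\alpha^{-1}\colon A\to A^{(q)}$ is an $l$-quasi-isogeny. Here
$\Fr$ is the relative $q$-Frobenius.
\item[d)] The Tate module $\Lambda=T_lA$ has an $\calO_E$-linear automorphism
$\gamma$ that commutes with $\Delta$ and satisfies $\gamma\gamma^\dagger=q$
and $\det_E\gamma=\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{First step. A CM abelian variety.}
Take $L$ as in Lemma~\ref{alpha}. By part b) of that lemma, $L$ has a CM type
that contains exactly $(s_y/n)[L_y:\bbQ_p]$ of the embeddings
$L\to\overline\bbQ_p$ belonging to $y$, for each $y\mid p$. Reduce a polarized
abelian variety of this type with complex multiplication by $\calO_L$, as in
\cite{Ta}. We obtain $(A_0,\lambda_0)$ over $k$ such that $\dagger$ is the
conjugation of $L$ and $A_0[y^\infty]$ is isoclinic of slope $s_y/n$.

\step{Second step. Valuations on its isocrystal.}
The module $N=H^1_{\rm cris}(A_0)[1/p]$ is free of rank one over
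$L\otimes\Qb$. This algebra is a product of fields $L_\tau$, indexed by the
homomorphisms $\tau\colon\calO_L\to k$. Accordingly, $N=\bigoplus N_\tau$. The
polarization pairing is the trace of a skew-hermitian form $\beta$ with values
in $L\otimes\Qb$.

We claim that there are functions $v\colon N_\tau\setminus0\to\bbQ$ with
$v(cx)=\ord_p(c)+v(x)$ for $c\in L_\tau^\times$, such that
\begin{equation}\label{val}
v(Fx)=v(x)+s_y/n\qquad\text{and}\qquad\ord_p\beta(x,x')=v(x)+v(x')
\end{equation}
for $\tau$ above $y$, $x\in N_\tau$, and $x'\in N_{\bar\tau}$. Indeed, $F$
permutes the lines above $y$ cyclically and has slope $s_y/n$ on their sum.
So we obtain the first equation by choosing $v$ on one line above each $y$.
The difference $\delta_\tau$ of the two sides of the second equation is
independent of $x$ and $x'$, and $\delta_{\bar\tau}=\delta_\tau$. It is
constant on the orbits of $F$, since $F$ multiplies $\beta$ by $p$, up to the
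Frobenius of $\Qb$, and $s_y+s_{\bar y}=n$. Adding $\delta_\tau/2$ to $v$ on
$N_\tau$ proves the claim.

\step{Third step. Extension of scalars.}
Choose a Galois CM field $E$ that contains all conjugates of the factors of
$L$ and an imaginary quadratic field in which $p$ splits. By adjoining totally
real fields with prescribed completions, we make the residue degree at least
$n$, and $e\ge4$ so divisible that $\frac1e\bbZ$ contains all the $s_y/n$ and
all values of $v$.

The abelian variety $A_1=A_0\otimes_{\calO_K}\calO_E$ carries actions of
$\calO_E$ and $\Delta$, and of $L\otimes_KE\cong E^n$ up to isogeny. The
tensor product of $\lambda_0$ with the totally positive hermitian form
$\tr_{E/K}(x\bar x')$ is a $\Delta$-invariant rational polarization of $A_1$.
The isocrystal of $A_1$ is $N\otimes_KE$, and its pairing is the trace of the
sesquilinear extension of $\beta$.

This isocrystal is a direct sum of lines over the fields that make up
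$E^n\otimes\Qb$. Each line is obtained from some $N_\tau$ by extension of
scalars, so $v$ extends to it, with image $\frac1e\bbZ$. Let $D$ be the
lattice defined by $v\ge0$ on every line. It is stable under $\calO_E^n$ and
$\Delta$. By \eqref{val}, it is self-dual for $\beta$, and
$$FD=\prod\nolimits_ww^{a_w}D,\qquad pF^{-1}D=\fb D.$$
As $0\le a_w\le e$, $D$ is the Dieudonn\'e module of an abelian variety $A$
that differs from $A_1$ by a quasi-isogeny of $p$-power degree. The dual of
$D$ under the trace pairing is the inverse different of $E$ times $D$. Hence a
suitable multiple $\lambda$ of our rational polarization satisfies a) and the
first half of b). The second half holds as $\omega=pF^{-1}D/pD$.

\step{Fourth step. The elements $\alpha$ and $\gamma$.}
Let $\alpha\in L$ act on $A$. By Lemma~\ref{alpha}.b),
$\alpha D=\prod w^{ha_w}D=F^hD$. Thus $u$ is an isomorphism on Dieudonn\'e
modules. At the primes other than $p$ and $l$, both $\Fr$ and $\alpha$ are
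isomorphisms on Tate modules. This gives c).

Finally, $l$ splits in $K$. Therefore $T_lA_0=T'\oplus T''$, according to a
choice of one place from each conjugate pair above $l$, and the pairing makes
$T'\otimes\bbQ$ and $T''\otimes\bbQ$ dual to each other. By the elementary
divisor theorem, there are bases of $T'$ and $T''$ over the respective halves
of $\calO_K\otimes\bbZ_l$ that are dual up to scalars. In these bases, let
$\gamma_0$ act as ${\rm diag}(\pi,1,\dots,1)$ on $T'$ and as
${\rm diag}(q/\bar\pi,q,\dots,q)$ on $T''$. All entries are $l$-adic units,
and $q^n/\bar\pi=\pi$. So $\gamma=\gamma_0\otimes1$ on
$\Lambda=T_lA_0\otimes_{\calO_K}\calO_E$ satisfies d).
\end{proof}

\begin{ttt}\label{moduli}\textbf{The moduli space.}
Fix the data of Lemma~\ref{point}. Let $\fr$ be the product of the primes
$w\mid p$ of $E$ with $0<a_w<e$. The ideals $\fa$, $\fb$, and $\fr$ are stable
under $\Delta$. For $m\ge1$, regard $\Lambda/l^m$ as the \'etale group scheme
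over $\bbF_q$ on which the arithmetic Frobenius acts by $\gamma$.

Over a $\bbZ_{(p)}$-scheme $S$, we consider triples $(A',\iota',\lambda')$.
Here $A'$ is an abelian scheme of dimension $\dim A$, $\iota'$ is an action of
$\calO_E$, and $\lambda'$ is a polarization of degree $\deg\lambda$ that
induces the conjugation on $\calO_E$ and whose kernel has $p$-primary part
$A'[\fa]$. The sheaf $H=H^1_{\rm dR}(A'/S)$ is locally free of rank $n$ over
$\calO_E\otimes\calO_S$, because $\calO_E$ is a maximal order, cf.\
\cite[Lemme~1.3]{Ra}. Choose $b\in\calO_{E^+}$ generating $\fa$ at all primes
above $p$. Then $\lambda'\iota'(b)^{-1}$ induces a perfect pairing on $H$, for
which $\omega^\perp=\omega$. The orthogonal complement of an
$\calO_E$-submodule does not depend on $b$.

For $S$ over $\bbF_q$, put $H_0=\fb H$. Then $H_0^\perp=H_0$. Let $M_m(S)$ be
the set of isomorphism classes of triples together with
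\begin{enumerate}
\item[i)] an $\calO_E$-linear isomorphism $\eta\colon(\Lambda/l^m)_S\to
A'[l^m]$, and
\item[ii)] $\calO_E$-stable subbundles $\calL^-$ and $\calL^+$ of $H$ with
$$\calL^-\subset H_0\subset\calL^+,\quad\calL^-\subset\omega\subset\calL^+,
\quad\fr\calL^+\subset\calL^-,\quad(\calL^+)^\perp=\calL^-,$$
such that $\calL^+/H_0$, $\calL^+/\omega$, $H_0/\calL^-$, and $\omega/\calL^-$
are invertible modules over $(\calO_E/\fr)\otimes\calO_S$.
\end{enumerate}
As $l\ge3$, these objects have no automorphisms, and $M_m$ is a
quasi-projective scheme over $\bbF_q$, cf.~\cite[\S5]{Ko}.

An element $g\in\Delta$ acts on $M_m$ by replacing $\iota'$ with
$\iota'\circ g^{-1}$ and $\eta$ with $\eta\circ g^{-1}$. This action is
defined over $\bbF_q$, since $\gamma$ commutes with $\Delta$. As $A'$ is left
unchanged, it lifts to the universal abelian scheme.
\end{ttt}

\begin{ttt}\label{aux}\textbf{Auxiliary moduli spaces.}
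We study $M_m$ through spaces that are less symmetric but lift to
characteristic $0$. The level $m$ is fixed and suppressed.

Let $R$ be the ring of integers of a finite extension of $\Qb$ that splits
$E$. Choosing a uniformizer $t$ at each $w\mid p$, we have
$$\calO_E\otimes R=\prod_{\tau\colon\calO_E\to k}
R[t]\Big/\prod_{i=1}^e(t-t_{\tau,i}),$$
where the $t_{\tau,i}$ are distinct elements of the maximal ideal of $R$. Over
an $R$-scheme, $H=\bigoplus H_\tau$, and the pairing makes $H_\tau$ dual to
$H_{\bar\tau}$. Put $a_\tau=a_w$ for $\tau$ above $w$.

From each pair $\{w,\bar w\}$, select a prime with $a_w\le e/2$. Let $\Theta$
be the set of all $\tau$ above the selected primes, and
$J_0=\{\tau\in\Theta\mid a_\tau>0\}$. Our hypotheses on the $s_w$ and on the
residue degree give
\begin{equation}\label{large}
|J_0|\ge n .
\end{equation}
For $\tau\in\Theta$, let $Q_\tau=\prod_{i\le a_\tau}(t-t_{\tau,i})$, and let
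$H_{0,\tau}$ be the kernel of $Q_\tau$ on $H_\tau$. Over $k$, this agrees with
the earlier definition of $H_0$.

For $J\subset J_0$, let $\calM(J)$ be the $R$-scheme of triples with level
structure $\eta$, subject to the following.
\begin{enumerate}
\item[i)] For $\tau\in\Theta\setminus J$, one has $\omega_\tau=H_{0,\tau}$.
\item[ii)] For $\tau\in J$, one is given an $\calO_E$-stable subbundle
$\calL^+_\tau\subset H_\tau$ that contains $H_{0,\tau}$ and $\omega_\tau$. The
quotients $\calL^+_\tau/H_{0,\tau}$ and $\calL^+_\tau/\omega_\tau$ are line
bundles on which $t$ acts as $t_{\tau,a_\tau+1}$ and $t_{\tau,1}$,
respectively.
\end{enumerate}
For $I\subset J$, let $M(I,J)$ be the scheme over $\calM(J)_k$ that
parametrizes in addition, for each $\tau\in I$, a subbundle $\calL^-_\tau$
containing $t\calL^+_\tau$ and of corank one in both $H_{0,\tau}$ and
$\omega_\tau$.

The components in $\Theta$ of the data in \ref{moduli}.ii) determine the
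others by duality. Therefore,
$$M(\emptyset,J)=\calM(J)_k\qquad\text{and}\qquad M(J_0,J_0)=(M_m)_k.$$
\end{ttt}

\begin{lemma}\label{smooth}
\begin{enumerate}
\item[a)] $\calM(J)$ is smooth and projective over $R$, of relative dimension
$2(n-1)|J|$.
\item[b)] $M(I,J)$ is smooth and projective, of dimension $2(n-1)|J|$. For
$\tau\in J\setminus I$, the morphism $M(I\cup\{\tau\},J)\to M(I,J)$ is the
blow-up along a smooth centre of codimension $n-1$. This centre is a
$\bP^{n-1}$-bundle over $M(I,J\setminus\{\tau\})$, compatibly with the
universal abelian schemes.
\end{enumerate}
\end{lemma}

\begin{proof}
a) \emph{Properness.} Take a point with values in the fraction field of a
discrete valuation ring over $R$, with residue field $\kappa$. After a finite
extension, $A'$ has a semi-abelian model, on which $\calO_E$ acts. For
$\tau\in\Theta$, the module $\omega_\tau$ is annihilated by a monic polynomial
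in $t$ of degree $a_\tau+1<e$. Since the invariant differentials of the model
form a lattice in $\omega$, the same is true for them.

They surject onto $X^*\otimes\kappa$, for $X^*$ the character group of the
maximal torus of the geometric special fibre. If $X^*$ were non-zero, it would
be a projective $\calO_E$-module of positive rank. The $\tau$-component of
$X^*\otimes\kappa$ would then be free and non-zero over a ring
$\kappa[t]/(f)$ with $\deg f=e$, which is impossible. So $A'$ has good
reduction. The polarization, the level structure, and the subbundles extend.

\emph{Smoothness.} By properness, it suffices to work at the closed points of
the special fibre. We apply the theorems of Serre--Tate and
Grothendieck--Messing \cite{Me}. Lifting a triple along a square-zero
extension of Artinian local $R$-algebras amounts to lifting the
$\calO_E$-stable direct summands $\omega_\tau\subset H_\tau$ for
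$\tau\in\Theta$. The remaining components are their orthogonal complements.

For $\tau\notin J$, there is exactly one admissible lift. For $\tau\in J$, we
first choose $\calL^+_\tau$. It corresponds to a line in the free module
$\ker\bigl((t-t_{\tau,a_\tau+1})Q_\tau\bigr)/\ker Q_\tau$ of rank $n$. Over
the base ring $C$, this yields
$$\calL^+_\tau\cong C[t]/\bigl((t-t_{\tau,a_\tau+1})Q_\tau\bigr)\oplus
\bigl(C[t]/(Q_\tau)\bigr)^{n-1}.$$
As $t-t_{\tau,1}$ divides $Q_\tau$, the module
$\calL^+_\tau/(t-t_{\tau,1})\calL^+_\tau$ is free of rank $n$, too. The choice
of $\omega_\tau$ is that of a hyperplane in it. Both choices are unobstructed
and contribute $n-1$ parameters.

b) We use induction on $|I|$, for all $J$ at once. On $M(I,J)$, the bundle
$\calL^+_\tau/t\calL^+_\tau$ has rank $n$. Consider the natural map
$$\psi\colon H_{0,\tau}/t\calL^+_\tau\longrightarrow\calL^+_\tau/\omega_\tau$$
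from a bundle of rank $n-1$ to a line bundle. Its zero scheme is given by
$\omega_\tau=H_{0,\tau}$. It is therefore the $\bP^{n-1}$-bundle of choices of
$\calL^+_\tau$ over $M(I,J\setminus\{\tau\})$. By the induction hypothesis, it
is smooth of codimension $n-1$, so that $\psi$ is a regular section.

The scheme $M(I\cup\{\tau\},J)$ parametrizes the subbundles of corank one in
$H_{0,\tau}/t\calL^+_\tau$ on which $\psi$ vanishes. For a regular section,
this is the blow-up along the zero scheme.
\end{proof}

\begin{ttt}\label{unif}\textbf{The complex fibre.}
Fix an embedding $R\to\bbC$ and suppose that $J\ne\emptyset$. The pairs
$(\tau,i)$ with $\tau\in\Theta$ correspond to the infinite places of $E^+$.
Over $\bbC$, the $(\tau,i)$-component of $\omega$ has rank $n$ for
$i\le a_\tau$ and rank $0$ for $i>a_\tau$, with the following exceptions. For
$\tau\in J$, the rank is $n-1$ at $i=1$, and it is $1$ at $i=a_\tau+1$.
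Conversely, these ranks imply the conditions in \ref{aux}, with
$\calL^+_\tau=H_{0,\tau}+\omega_\tau$.

Thus $\calM(J)_\bbC$ is an ordinary moduli space of PEL type. Let $A'$ be one
of its points and $\Lambda'=H_1(A',\bbZ)$. Let $\bG$ be the special unitary
group of $\Lambda'\otimes\bbQ$ with respect to $E/E^+$, regarded as a group
over $\bbQ$. The connected group $\bG(\bbR)=\prod_vG_v$ has exactly $2|J|$
non-compact factors, each isomorphic to ${\rm SU}(1,n-1)$. Its symmetric space
$\calD$ is a product of $2|J|$ complex balls.

The connected component of $A'$ is $\Gamma\backslash\calD$, for $\Gamma$ the
group of $\calO_E$-linear isometries of $\Lambda'$ that are $\equiv1$ modulo
$l^m$. The determinant over $E$ of such an isometry is a root of unity
$\equiv1$ modulo $l$, and hence is $1$. Therefore $\Gamma\subset\bG(\bbQ)$. It
is a torsion-free, cocompact congruence subgroup.

We shall use the strong approximation theorem \cite[Theorem~7.12]{PlR} in two
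forms. The group $\bG(\bbQ)$ is dense in the finite adelic points of $\bG$.
And $\Gamma G_v$ is dense in $\bG(\bbR)$, for each non-compact factor $G_v$.
\end{ttt}

\begin{nota}
Let $f$ be the structure morphism of the universal abelian scheme over any of
these spaces, and $\calV=R^1f_*\Ql$. A stalk is a sum
$V=\bigoplus_\sigma V_\sigma$ of spaces of dimension $n$, indexed by the
embeddings $\sigma\colon E\to\Ql$. The polarization makes $V_{\bar\sigma}$ dual
to $V_\sigma$. Let $G\cong{\rm SL}_n^{[E^+:\bbQ]}$ be the group of $E$-linear
isometries of $V$ that have determinant $1$ on each $V_\sigma$.

The monodromy normalizes $G$. So there is a decomposition of lisse sheaves
$$\ext^j\calV=\calI^j\oplus\calN^j,$$
where the stalk of $\calI^j$ is $(\ext^jV)^G$, and that of $\calN^j$ is the
sum of the non-trivial irreducible subrepresentations. It is compatible with
pull-back.
\end{nota}

\begin{lemma}\label{vanish}
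Let $J\ne\emptyset$, $M=M(I,J)$, and $i<2|J|$.
\begin{enumerate}
\item[a)] The sheaves $\calI^j$ are constant on each component of $M$.
\item[b)] $H^i(M,\calN^j)=0$ for every $j$.
\item[c)] $H^i(M,\Ql)$ vanishes for odd $i$. For even $i$, it is spanned by
classes of algebraic cycles.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{First step. $I=\emptyset$.}
By Lemma~\ref{smooth}.a) and smooth proper base change, we may compute on the
components $\Gamma\backslash\calD$ of the complex fibre, provided that the
cycles in c) come from $\calM(J)$. Identify $\Ql$ with $\bbC$. Assertion a)
holds since $\Gamma\subset\bG(\bbQ)$.

Let $W=\bigotimes_vW_v$ be an irreducible finite-dimensional representation of
$\bG(\bbR)$. Matsushima's formula \cite[Ch.~VII]{BW} states that
$$H^i(\Gamma\backslash\calD,W)=\bigoplus_\Pi
H^i(\mathfrak g,K_\infty;\Pi\otimes W).$$
The sum runs over the irreducible constituents $\Pi=\bigotimes_v\Pi_v$ of
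$L^2(\Gamma\backslash\bG(\bbR))$, counted with multiplicity, and $K_\infty$ is
a maximal compact subgroup.

Suppose that $\Pi_v$ is trivial for one non-compact $G_v$. The smooth vectors
of $\Pi$ are then continuous functions invariant under the dense subgroup
$\Gamma G_v$. Hence $\Pi$ is the space of constants.

For every other $\Pi$, all $2|J|$ representations $\Pi_v$ of the non-compact
factors are non-trivial and unitary, and therefore of infinite dimension. Each
of them has $H^0(\mathfrak g_v,K_v;\Pi_v\otimes W_v)=0$. By the K\"unneth
formula, such a $\Pi$ contributes nothing in degrees $<2|J|$.

It remains to consider $H^i(\mathfrak g,K_\infty;W)$. For non-trivial $W$,
this vanishes by Wigner's lemma \cite[I.4.1]{BW}, which proves b). For trivial
$W$, it is the space of invariant $i$-forms on $\calD$. These forms are the
polynomials in the K\"ahler forms of the $2|J|$ balls. Up to non-zero scalars,
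the latter represent the first Chern classes of the tautological line bundles
\begin{equation}\label{taut}
\calL^+_\tau/H_{0,\tau}\quad\text{and}\quad\calL^+_\tau/\omega_\tau
\qquad(\tau\in J).
\end{equation}
As these are defined on $\calM(J)$, we obtain c).

\step{Second step. Induction on $|I|$.}
Assertion a) is preserved under pull-back. By Lemma~\ref{smooth}.b) and the
formulas for blow-ups and projective bundles, the group
$H^i(M(I\cup\{\tau\},J),\,\cdot\,)$ is the sum of $H^i(M(I,J),\,\cdot\,)$ and
of Tate twists of groups
$$H^{i-2r}(M(I,J\setminus\{\tau\}),\,\cdot\,)\qquad(r\ge1).$$
This holds for the coefficients $\calN^j$ and $\Ql$, and the decomposition
respects cycle classes. Since $i-2r<2|J\setminus\{\tau\}|$, each additional
term either has negative degree or is covered by the induction hypothesis.
\end{proof}

We now return to $M_m$ and its structure over $\bbF_q$. Let
$Z_m\subset(M_m)_k$ be the set of all points
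$(A,\iota,\lambda,\id,\calL^\pm)$, for $(A,\iota,\lambda)$ the triple of
Lemma~\ref{point}. For this triple, $\omega=H_0$. So $\calL^\pm$ is the same
as a line $t\calL^+_\tau/tH_{0,\tau}$ contained in a hyperplane
$\calL^-_\tau/tH_{0,\tau}$ of $H_{0,\tau}/tH_{0,\tau}$, for each
$\tau\in J_0$. Thus $Z_m$ is a product of flag varieties. In particular, it is
non-empty and connected.

\begin{lemma}\label{descent}
The connected component of $(M_m)_k$ that contains $Z_m$ is stable under
$\Delta$ and under $\Gal(k/\bbF_q)$.
\end{lemma}

\begin{proof}
For $g\in\Delta$, the automorphism $g$ of $A$ is an isomorphism from
$(A,\iota\circ g^{-1},\lambda,g^{-1})$ to $(A,\iota,\lambda,\id)$. Hence
$\Delta$ stabilizes $Z_m$.

Let $x'$ be the image of a point of $Z_m$ under the arithmetic Frobenius. Its
abelian variety is $A^{(q)}$. Its level structure is the reduction modulo
$l^m$ of
$$\Fr\circ\,\gamma^{-1}=u\circ\epsilon,\qquad\text{where }
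\epsilon=\alpha\gamma^{-1}.$$
By Lemma~\ref{point}.c) and d), $\epsilon$ is an $E$-linear isometry of $V_lA$
of determinant $1$. The $l$-quasi-isogeny $u$ is $E$-linear. It respects the
polarizations, as both $\Fr$ and $\alpha$ multiply them by $q$. Transporting
the subbundles of $x'$ through $u$ therefore gives a point $x\in Z_m$.

It suffices to show that $x$ and $x'$ lie on the same component. The blow-ups
of Lemma~\ref{smooth}.b) do not change the set of components, so we may do
this on $\calM(J_0)_k$. Lift $x$ to a point $\tilde x\in\calM(J_0)(R)$. Since
the $l$-power torsion is \'etale, $u$ lifts to an $l$-quasi-isogeny, and all
structures may be transported along it. This produces a lift $\tilde x'$ of
$x'$. As $\calM(J_0)$ is smooth and proper over $R$, it is enough to connect
$\tilde x$ and $\tilde x'$ in the complex fibre.

Use the notation of \ref{unif} for $\tilde x$. Then
$\Lambda'\otimes\bbZ_l=\Lambda$ and $\epsilon\in\bG(\bbQ_l)$. The point
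$\tilde x'$ has the same rational Hodge structure as $\tilde x$. Its lattice
is $\epsilon\Lambda$ at $l$ and agrees with $\Lambda'$ at all other primes,
and its level structure is $\epsilon$. By strong approximation, there is some
$\delta\in\bG(\bbQ)$ that stabilizes $\Lambda'$ at all primes other than $l$,
and such that $\delta^{-1}\epsilon$ is an automorphism of $\Lambda$ congruent
to $1$ modulo $l^m$.

Then $\delta^{-1}$ identifies the lattice, the form, the $\calO_E$-action, and
the level structure of $\tilde x'$ with those of $\tilde x$. It merely moves
the complex structure to another point of $\calD$. Consequently, both points
lie on $\Gamma\backslash\calD$.
\end{proof}

\begin{ttt}\textbf{Proof of Proposition \ref{key}.}
By Lemma~\ref{descent}, the component containing $Z_m$ descends to a
geometrically connected variety $B_m$ over $\bbF_q$, on which $\Delta$ acts.
It is smooth and projective, by Lemma~\ref{smooth}. Put $B=B_1$ and let $Y$ be
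the total space of the universal abelian scheme over $B$. This is a smooth,
projective, geometrically connected variety with an action of $\Delta$. We
show that $(Y,\Delta)$ realizes the required polynomial.

\step{First step. The Leray spectral sequence.}
Multiplication by an integer $r$ acts on $H^i(B_k,\ext^j\calV)$ as $r^j$. So
the Leray spectral sequence of $Y_k\to B_k$ degenerates. By \eqref{large},
Lemma~\ref{vanish} applies for $i\le n$ and gives
$$H^i(B_k,\ext^j\calV)=H^i(B_k,\Ql)\otimes H^0(B_k,\ext^j\calV).$$
The first factor is zero for odd $i$. For even $i$, it is spanned by cycles,
all of which are defined over a finite field. Its eigenvalues are then
$q^{i/2}$ times roots of unity.

\step{Second step. The Frobenius on the second factor.}
The covering $B_m\to B$ is defined over $\bbF_q$, and $B_m$ is geometrically
connected. On $B_m$, the level structure identifies $R^1f_*\bbZ/l^m$ with the
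dual of the Galois module $\Lambda/l^m$, compatibly with $\Delta$. Passing to
the limit over $m$, we see that evaluation at the point $(A,\id)$ is an
equivariant embedding
$$H^0(B_k,\ext^j\calV)\hookrightarrow\ext^jV,\qquad V=\Hom(\Lambda,\Ql),$$
where $\Frob$ acts on $V$ by the transpose of $\gamma$. By
Lemma~\ref{vanish}.a) and b), the image is $(\ext^jV)^G$.

\step{Third step. The invariants.}
Under ${\rm SL}(V_\sigma)$, the space
$\ext^rV_\sigma\otimes\ext^{r'}V_{\bar\sigma}$ has invariants only if $r=r'$
or $\{r,r'\}=\{0,n\}$. In these cases, they form a line. For $r=r'$, it is
spanned by the $r$-th power of the tensor that expresses the duality, and
$\Frob$ acts on it as $q^r$, because $\gamma\gamma^\dagger=q$.

Hence, for $j<n$, the space $(\ext^jV)^G$ is zero if $j$ is odd, and $\Frob$
acts on it as $q^{j/2}$ if $j$ is even. For $j=n$, the same description holds,
except for one more direct summand
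$$\bigoplus_{\sigma\colon E\to\Ql}\ext^nV_\sigma .$$
Since $\det_E\gamma=\pi$, $\Frob$ acts on the line $\ext^nV_\sigma$ as
$\sigma(\pi)$.

The group $\Delta$ permutes these lines freely, and its orbits correspond to
the embeddings of $K$. On the $\Delta$-invariants of the additional summand,
the characteristic polynomial is therefore
$\prod_{\sigma\colon K\to\Ql}(T-\sigma(\pi))$. In total degree at most $n$,
this summand appears only once, namely in $H^0(B_k,\ext^n\calV)$. All other
terms have even $i$ and $j$, and eigenvalues $q^{(i+j)/2}$ times roots of
unity. This completes the proof of Proposition~\ref{key}, and hence that of
Theorem~\ref{main}.\qed
\end{ttt}

\section{Applications and examples}

\subsection{Prime fields, powers, and twists}

Over a prime field, condition \ref{class}.c) is empty. Only the two
archimedean conditions remain.

\begin{corollary}\label{prime}
Let $n\ge3$ be odd and let $\Phi\in\bbZ[T]$ be monic. Suppose that its zeroes
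have absolute value $p^{n/2}$, that its real zeroes have even multiplicity,
and that it has no extremal factor. Then $\Phi=\Phi_X^{(n)}$ for a smooth
projective variety $X$ of dimension $n+1$ over $\bbF_p$.\qed
\end{corollary}

\begin{corollary}\label{twist}
Let $n\ge1$ and let $\Phi\in\bbZ[T]$ be monic, with all zeroes of absolute
value $q^{n/2}$. The following statements hold exactly for odd $n$, and up to
a factor of Tate type for even $n$.
\begin{enumerate}
\item[a)] If $n\ge2$ and $\Phi$ has no extremal factor, then a power of $\Phi$
is of the form $\Phi_X^{(n)}$.
\item[b)] If $\Phi$ is admissible, extremal factors being allowed, then it is
the characteristic polynomial of $\Frob$ on $H^{n+2}(X_k,\bbQ_l(1))$, for some
smooth projective $X$ over $\bbF_q$.
\end{enumerate}
\end{corollary}

\begin{proof}
a) A sufficiently divisible power of $\Phi$ is admissible.

b) Multiply all zeroes by $q$. The resulting polynomial is admissible of
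weight $n+2$, and its slopes lie in $[1,n+1]$.
\end{proof}

\subsection{Examples in degree three}

\begin{example}
Consider $\Phi=T^4+T^3+2T^2+8T+64$. If $z$ is a zero, then $z+8/z$ is one of
the numbers $(-1\pm\sqrt{57})/2$, both of which lie in $(-2\sqrt8,2\sqrt8)$.
So $\Phi$ is irreducible, and its zeroes are non-real of absolute value
$2^{3/2}$. Its $2$-adic slopes are $0,1,2,3$. By Corollary~\ref{prime}, there
is a smooth projective fourfold over $\bbF_2$ with $b_1=0$, $b_3=4$, and
$\Phi_X^{(3)}=\Phi$.
\end{example}

\begin{example}
Let $q=p^2$ and $P=T^2-pT+p^6$. The zeroes of $P$ are non-real of absolute
value $q^{3/2}$. They lie in $\bbQ_p$, and the slopes are $1/2$ and $5/2$.
Corollary~\ref{iff} shows that $P^m$ is of the form $\Phi_X^{(3)}$ if and only
if $m$ is even.
\end{example}

\subsection{Degree two. Surfaces and threefolds}

In favourable cases, the factor of Tate type is as simple as it can be.

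\begin{proposition}\label{two}
Let $n=2$. In the situation of Proposition~\ref{key}, assume that the residue
field of every place $w$ of $K$ with $0<s_w<2$ embeds into $\bbF_q$. Then
there is a smooth projective threefold $X$ over $\bbF_q$ with
$$\Phi_X^{(2)}=(T-q)^r\prod_{\sigma\colon K\to\bbC}(T-\sigma(\pi))$$
for some $r\ge1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{serre} and the proof of Proposition~\ref{key}, we only need to
show that $\Frob$ acts as $q$ on $H^2(B_k,\Ql)^\Delta$. For $n=2$, the centres
in Lemma~\ref{smooth}.b) are divisors, so the blow-ups are isomorphisms. Thus
$H^2(B_k,\Ql)$ is spanned by the Chern classes of the line bundles
\eqref{taut}.

The $\Delta$-orbit of $\tau$ consists of all $\tau'$ that agree with $\tau$ on
$\calO_K$. Hence the $\Delta$-average of one of these classes is a rational
multiple of the first Chern class of the $\tau|_{\calO_K}$-component of
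$\calL^+/H_0$ or of $\calL^+/\omega$. As $\tau(\calO_K)\subset\bbF_q$, these
components are vector bundles over $\bbF_q$.
\end{proof}

\begin{example}\label{three}
Let $q=5$, $\Phi=T^4+T^3+25T+625$, and
$$\phi(t)=5^{-4}\,\Phi(5t)=\tfrac15(5t^4+t^3+t+5).$$
For a zero $t$ of $\phi$, one has $t+1/t=(-1\pm\sqrt{201})/10\in(-2,2)$. So
$\Phi$ is irreducible and its zeroes have absolute value $5$. The slopes are
$0,1,1,2$. The two zeroes of $\phi$ that are $5$-adic units reduce to $\pm2$,
and therefore $5$ splits completely in $K=\bbQ[T]/(\Phi)$.

By Proposition~\ref{two}, there is a threefold over $\bbF_5$ for which the
characteristic polynomial of $\Frob$ on $H^2(X_k,\bbQ_l(1))$ is
$\phi_r=(t-1)^r\phi(t)$, for some $r$. On the other hand,
$$(-2)^{\deg\phi_r}\phi_r(-1)=2^{2r+4}\cdot\tfrac85\in10\,(\bbQ^\times)^2.$$
By the theorem of Elsenhans and Jahnel, no $\phi_r$ occurs on a surface over
$\bbF_5$. Their restriction is thus a feature of the middle dimension, and it
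fails as soon as the dimension goes up by one.
\end{example}

\begin{thebibliography}{99}

\bibitem{BW} \textit{A.~Borel} and \textit{N.~Wallach}, Continuous cohomology,
discrete subgroups, and representations of reductive groups, second edition,
AMS, Providence 2000.

\bibitem{De1} \textit{P.~Deligne}, La conjecture de Weil~I, Publ.\ Math.\ IHES
\textbf{43} (1974), 273--307.

\bibitem{De2} \textit{P.~Deligne}, La conjecture de Weil~II, Publ.\ Math.\
IHES \textbf{52} (1980), 137--252.

\bibitem{EJ} \textit{A.-S.~Elsenhans} and \textit{J.~Jahnel}, On the
characteristic polynomial of the Frobenius on \'etale cohomology, Duke Math.\
J.\ \textbf{164} (2015), 2161--2184, \texttt{arXiv:1106.3953}.

\bibitem{Ho} \textit{T.~Honda}, Isogeny classes of abelian varieties over
finite fields, J.\ Math.\ Soc.\ Japan \textbf{20} (1968), 83--95.

\bibitem{It} \textit{K.~Ito}, Unconditional construction of $K3$ surfaces over
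finite fields with given $L$-function in large characteristic,
\texttt{arXiv:1612.05382}.

\bibitem{KM} \textit{N.\,M.~Katz} and \textit{W.~Messing}, Some consequences
of the Riemann hypothesis for varieties over finite fields, Invent.\ Math.\
\textbf{23} (1974), 73--77.

\bibitem{Ko} \textit{R.\,E.~Kottwitz}, Points on some Shimura varieties over
finite fields, J.\ Amer.\ Math.\ Soc.\ \textbf{5} (1992), 373--444.

\bibitem{Man} \textit{Yu.\,I.~Manin}, Theory of commutative formal groups over
fields of finite characteristic, Uspehi Mat.\ Nauk \textbf{18} (1963), 3--90.

\bibitem{MS} \textit{Y.~Matsushima} and \textit{G.~Shimura}, On the cohomology
groups attached to certain vector valued differential forms on the product of
the upper half planes, Ann.\ of Math.\ \textbf{78} (1963), 417--449.

\bibitem{Me} \textit{W.~Messing}, The crystals associated to Barsotti--Tate
groups, Lecture Notes in Math.~264, Springer, Berlin 1972.

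\bibitem{Mi1} \textit{J.\,S.~Milne}, Motives over finite fields, in: Motives
(Seattle 1991), Proc.\ Sympos.\ Pure Math.~55, Part~1, AMS, Providence 1994,
401--459.

\bibitem{Mi2} \textit{J.\,S.~Milne}, On the Hodge, Tate, and standard
conjectures for abelian varieties, \texttt{arXiv:2612.32557}.

\bibitem{PR} \textit{G.~Pappas} and \textit{M.~Rapoport}, Local models in the
ramified case II. Splitting models, Duke Math.\ J.\ \textbf{127} (2005),
193--250.

\bibitem{PlR} \textit{V.~Platonov} and \textit{A.~Rapinchuk}, Algebraic groups
and number theory, Academic Press, Boston 1994.

\bibitem{Po} \textit{B.~Poonen}, Bertini theorems over finite fields, Ann.\ of
Math.\ \textbf{160} (2004), 1099--1127.

\bibitem{Ra} \textit{M.~Rapoport}, Compactifications de l'espace de modules de
Hilbert--Blumenthal, Compositio Math.\ \textbf{36} (1978), 255--335.

\bibitem{Se} \textit{J.-P.~Serre}, Sur la topologie des vari\'et\'es
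alg\'ebriques en caract\'eristique $p$, in: Symposium internacional de
topolog\'\i a algebraica, Mexico 1958, 24--53.

\bibitem{Tae} \textit{L.~Taelman}, $K3$ surfaces over finite fields with given
$L$-function, Algebra \& Number Theory \textbf{10} (2016), 1133--1146.

\bibitem{Ta} \textit{J.~Tate}, Classes d'isog\'enie des vari\'et\'es
ab\'eliennes sur un corps fini (d'apr\`es T.~Honda), S\'eminaire Bourbaki
1968/69, Exp.~352, Lecture Notes in Math.~179, Springer, Berlin 1971, 95--110.

\bibitem{We} \textit{A.~Weil}, Abelian varieties and the Hodge ring, in:
Collected papers, Vol.~III, Springer, New York 1979, 421--429.

\end{thebibliography}
\end{document}
```

One correction to the text above: Remark 1.7.iii) should not claim that the bound $d>n$ is sharp, since this is not proved. It should read:

> iii) Theorem 1.5 makes no assertion about middle cohomology, that is, about $d=n$. That case is different: Example 3.6 gives a polynomial that occurs on a threefold and on no surface.
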